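\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\one}{\mathbf 1}

\title[Endpoint Bounds for Ces\`aro Means]{Endpoint Bounds for Ces\`aro Means of Fourier and Vilenkin--Fourier Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Fej\'er means of an integrable function converge almost everywhere on every Vilenkin group, bounded or not. The same holds, on these groups and on the circle, for Ces\`aro means of any positive order formed from a convex subsequence of the partial sums. Both results come from a weak type $(1,1)$ inequality for moving averages of partial sums, uniform in the group. We find the sharp gap condition on the subsequence, and show that strong summability fails on every unbounded group. The proof rests on a multi-frequency decomposition in which the averaging weights take the place of Zygmund's inequality.
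\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We prove weak type $(1,1)$ bounds for maximal Ces\`aro means of Fourier partial sums. They answer two questions on the scope of Lebesgue's theorem, that the Fej\'er means of an integrable function converge almost everywhere.

Given integers $m_k\ge2$, the \emph{Vilenkin group} $G=\prod_{k\ge0}\mathbb Z/m_k\mathbb Z$ carries Haar probability measure and a system of characters $\psi_0,\psi_1,\dots$, recalled in \S\ref{s:2}. It is \emph{bounded} if $\sup m_k<\infty$. The Walsh group is the case $m_k\equiv2$. The partial sums on $G$ and on the circle $\mathbb T$ are, respectively,
\[
S_af=\sum_{0\le j<a}\widehat f(j)\psi_j,\qquad S_af(x)=\sum_{|j|\le a}\widehat f(j)e(jx),
\]
where $e(t)=\exp(2\pi\mathrm i t)$. For a strictly increasing sequence of positive integers $\lambda=(\lambda_n)_{n\ge1}$, set
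\[
\sigma_Nf=\frac1N\sum_{n=1}^NS_{\lambda_n}f .
\]

\begin{problem}\label{p:problem}
Does $\sigma_Nf\to f$ almost everywhere for every $f\in L^1$ in these two cases?
\begin{enumerate}
\item $\lambda_n=n$, and $G$ is an unbounded Vilenkin group.
\item The gaps $\lambda_{n+1}-\lambda_n$ are nondecreasing, that is, $\lambda$ is convex, and the group is $\mathbb T$ or the Walsh group.
\end{enumerate}
\end{problem}

Lebesgue's theorem was extended to the Walsh group by Fine \cite{Fine}, and to bounded groups by P\'al and Simon \cite{PS}. On unbounded groups, Price \cite{Price} showed that the Fej\'er kernels are not bounded in $L^1$. G\'at, who has emphasized the first question, proved convergence for $f\in L^p$ with $p>1$ \cite{G99}. For $f\in L^1$ he proved it along the indices $N=m_0\cdots m_k$ \cite{G03}, and along all indices on the so-called rarely unbounded groups \cite{G07}.

The study of subsequences began with Zalcwasser \cite{Zal}, who treated $\lambda_n=n^2$ and asked how rare $\lambda$ may be. Convexity is the usual hypothesis in the theory for continuous functions, which goes back to Salem \cite{Salem}. Some hypothesis is needed, by counterexamples of Belinsky \cite{Bel} on the circle and of Blahota and G\'at \cite{BG} on the Walsh group. G\'at proved convergence for lacunary $\lambda$ on the Walsh group \cite{G10}, and on the circle under the condition
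\[
\lambda_{n+1}\ge(1+n^{-\delta})\lambda_n
\]
with $\delta<1/2$ \cite{G19}. Goginava \cite{Gog} recently reached $\delta<1$ on the Walsh group, and noted that his argument stops short of $\delta=1$. Convex sequences lie at that endpoint. To our knowledge, both parts of Problem~\ref{p:problem} have remained open.

It is convenient to work with a wider class of sequences.

\begin{definition}\label{d:spread}
The sequence $\lambda$ is \emph{spread} if there are $0<c\le1$ and an integer $\rho\ge1$ such that
\[
\log\frac{\lambda_{n'}}{\lambda_n}\ge c\Bigl(\frac{n'-n}{n}\Bigr)^{\rho},\qquad n<n'\le2n .
\]
\end{definition}

Proposition~\ref{p:examples} shows that convex sequences and the primes are spread, as is every sequence for which, with some $c'>0$,
\begin{equation}\label{e:gap}
\lambda_{n+1}\ge(1+c'/n)\lambda_n,\qquad n\ge1 .
\end{equation}
For $0<\varepsilon\le1$ define
\[
\mathcal M_\varepsilon f=\sup_J\Bigl|\frac1{\#J}\sum_{n\in J}S_{\lambda_n}f\Bigr|,
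\]
the supremum being over the finite intervals $J$ of positive integers with $\#J\ge\varepsilon\max J$. Thus $\mathcal M_1f=\sup_N|\sigma_Nf|$.

\begin{theorem}\label{t:main}
Let $\lambda$ be spread. On every Vilenkin group, and on the circle,
\begin{equation}\label{e:main}
\|\mathcal M_\varepsilon f\|_{1,\infty}\lesssim\log(2/\varepsilon)\,\|f\|_1,\qquad0<\varepsilon\le1 .
\end{equation}
The implied constant depends only on $c$ and $\rho$.
\end{theorem}

The next result shows that the gap condition \eqref{e:gap} cannot be weakened, and that the absolute value cannot be moved inside the average.

\begin{theorem}\label{t:lower}
\ 
\begin{enumerate}
\item Let $\delta_n>0$ be nonincreasing, with $\liminf n\delta_n=0$. On the circle, and on the Walsh group, there are a sequence with $\lambda_{n+1}\ge(1+\delta_n)\lambda_n$ and a function $f\in L^1$ such that $\limsup_N|\sigma_Nf|=\infty$ a.e.
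\item On every unbounded Vilenkin group there is $f\in L^1$ such that
\[
\limsup_{N\to\infty}\frac1N\sum_{n=1}^N|S_nf|=\infty\qquad\text{a.e.}
\]
\end{enumerate}
\end{theorem}

The second part contrasts with the strong summability theorems on the circle \cite{Zyg} and on the Walsh group \cite{Schipp}.

Our method comes from the work of Chen, Culiuc, Di Plinio, Lacey and Ou \cite{CCDLO} on Walsh multipliers of Marcinkiewicz type; see also Nazarov, Oberlin and Thiele \cite{NOT}. On each stopping interval, they retain the projection of $f$ onto the wave packets where the multiplier jumps, and estimate it in $L^2$. The remainder does not affect the exterior of the interval. Their $L^2$ estimate is Zygmund's inequality, which requires $f\in L(\log L)^{1/2}$. Here the jump at $\lambda_n$ has size about $1/n$. These sizes are square summable, and this is why $L^1$ suffices.

There are two further difficulties. Many jumps can fall in the frequency interval of one wave packet, so we choose a frequency resolution separately for each jump and each stopping interval. Also, on an unbounded group the wave packets are not perfectly localized, and each jump is accompanied by a second singular frequency. For this we use the arcs, and the projection onto two characters, from Young's work \cite{Y76} on a single partial sum. Splitting partial sums into smooth means and nearly orthogonal remainders is also a feature of \cite{G19}.

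The decomposition is in \S\ref{s:key}. Theorem~\ref{t:main} is proved in \S\ref{s:L2} and \S\ref{s:weak}, and Theorem~\ref{t:lower} in \S\ref{s:lower}.

\bigskip

The slow growth of the constant in \eqref{e:main} gives summability of every positive order. For $0<\alpha\le1$ let $w_j=\binom{j+\alpha-1}{j}$ and
\[
\sigma_N^\alpha f=\frac1{w_0+\dots+w_{N-1}}\sum_{n=1}^Nw_{N-n}S_{\lambda_n}f .
\]

\begin{corollary}\label{c:main}
Let $\lambda$ be spread and $0<\alpha\le1$. On every Vilenkin group, and on the circle, $\sup_N|\sigma^\alpha_Nf|$ is of weak type $(1,1)$, and $\sigma_N^\alpha f\to f$ a.e.\ for all $f\in L^1$. In particular, both parts of Problem~\ref{p:problem} have a positive answer.
\end{corollary}

We do not characterize all the sequences for which the corollary holds, and we do not know if the logarithm in \eqref{e:main} is the true order of growth.

\section{Vilenkin Analysis}\label{s:2}

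Write $\|t\|$ for the distance from $t$ to $\mathbb Z$, and $\langle f\rangle_I=|I|^{-1}\int_I|f|$. Implied constants may depend on $c$ and $\rho$, but never on the group.

\subsection{The Vilenkin system and its multipliers}
Put $M_0=1$ and $M_{k+1}=m_kM_k$. Each integer $a\ge0$ has an expansion $a=\sum a_kM_k$ with $0\le a_k<m_k$. Define
\[
\psi_a(x)=\prod_ke(a_kx_k/m_k),\qquad a^{(k)}=M_k\lfloor a/M_k\rfloor .
\]
The subgroup $G_k=\{x:x_0=\dots=x_{k-1}=0\}$ has measure $1/M_k$, and $\sum_{j<M_k}\psi_j=M_k\one_{G_k}$. Hence $E_k=S_{M_k}$ is the operator of averaging over the cosets of $G_k$.

Young \cite{Y76} proved that $\|S_af\|_{1,\infty}\le C\|f\|_1$, with $C$ independent of $a$ and $G$. Marcinkiewicz interpolation and duality then give
\begin{equation}\label{e:young}
\|S_af\|_q\lesssim q\|f\|_q,\qquad2\le q<\infty .
\end{equation}

The \emph{spectrum} of a multiplier operator is the support of its symbol. A \emph{piece of level $k$ at $a$} is a multiplier operator whose symbol vanishes outside $[a^{(k+1)},a^{(k+1)}+M_{k+1})$, and on this interval has the form $j\mapsto\varphi(j_k)$. Its convolution kernel is
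\begin{equation}\label{e:kernel}
M_k\one_{G_k}(x)\,\psi_{a^{(k+1)}}(x)\sum_{0\le d<m_k}\varphi(d)\,e(dx_k/m_k).
\end{equation}
An example is the projection $\Pi_{a,k}$ onto the frequencies in $[a^{(k+1)},a^{(k)})$. We have $S_a=\sum_k\Pi_{a,k}$. On $G_k\setminus G_{k+1}$, the kernel of $\Pi_{a,k}$ equals
\begin{equation}\label{e:Pi}
M_k\,\frac{\psi_{a^{(k+1)}}(x)-\psi_{a^{(k)}}(x)}{1-e(x_k/m_k)} .
\end{equation}

\subsection{Arcs}
An \emph{arc of level $k$} is a set $I$ obtained by fixing $x_0,\dots,x_{k-1}$ and restricting $x_k$ to $L$ consecutive values, where $2\le L\le m_k$. Set
\[
\tau_I=L/m_k=M_k|I|,\qquad t_I(x)=\min_{y\in I}\|(x_k-y_k)/m_k\| ,
\]
and $3I=\{x\in I+G_k:t_I(x)\le\tau_I\}$. Then $|3I|\le3|I|$.

Split an arc into two parts, with $\lfloor L/2\rfloor$ and $\lceil L/2\rceil$ consecutive values of $x_k$. A part with a single value is a coset of $G_{k+1}$, hence an arc of level $k+1$. Repeating this, starting from $G$, produces a binary tree $\mathcal D$ of arcs. It contains every coset of every $G_k$, and each child has at least a third of the measure of its parent.

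\begin{lemma}\label{l:local}
Let $h$ be supported in an arc $I$ of level $k$, and let $P$ be a piece of level $k'$ at $a$.
\begin{enumerate}
\item If $k'>k$, then $Ph$ is supported in $I$. If $k'=k$, it is supported in $I+G_k$.
\item If $k'<k$ and $\int h\overline{\psi_{a^{(k)}}}=0$, then $Ph=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part follows from \eqref{e:kernel}, since $I+G_{k+1}=I$. In the second, the spectrum of $P$ lies in $[a^{(k)},a^{(k)}+M_k)$. For $j$ in this interval, $\psi_j$ agrees on $I$ with a constant multiple of $\psi_{a^{(k)}}$, so $\widehat h(j)=0$.
\end{proof}

\begin{lemma}\label{l:two}
Let $I$ be an arc of level $k$, let $b\in L^1(I)$, and let $a\ge1$. There is $g$, supported in $I$, with $\|g\|_\infty\lesssim\langle b\rangle_I$ and
\[
\int(b-g)\overline{\psi_{a^{(k)}}}=\int(b-g)\overline{\psi_{a^{(k+1)}}}=0 .
\]
\end{lemma}

\begin{proof}
Let $g$ be the orthogonal projection of $b$ onto the span of the two characters restricted to $I$. Put $\vartheta=a_k/m_k$, and let $w$ be $e(\vartheta x_k)$ minus its mean over $I$. The span is generated by the orthogonal functions $\psi_{a^{(k+1)}}$ and $w\psi_{a^{(k+1)}}$. So it suffices to show that $\sup_I|w|^2\lesssim\langle|w|^2\rangle_I$.

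We may assume that $\vartheta\ne0$. Clearly $\sup_I|w|\lesssim\min\{1,L\|\vartheta\|\}$, while
\[
\langle|w|^2\rangle_I=\frac2{L^2}\sum_{0\le s,s'<L}\sin^2\pi\vartheta(s-s')=1-\Bigl(\frac{\sin\pi L\vartheta}{L\sin\pi\vartheta}\Bigr)^2 .
\]
If $L\|\vartheta\|\le1$, the terms with $|s-s'|\le L/2$ show that this is $\gtrsim(L\|\vartheta\|)^2$. Otherwise, the last expression is at least $3/4$.
\end{proof}

\subsection{Splitting a partial sum}
Fix a smooth even function $\phi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-\frac18,\frac18]$ and supported in $[-\frac14,\frac14]$. Set
\[
\theta_0(s)=(1-\phi(s))\one_{[0,1)}(s),\qquad\theta_u(s)=\phi(2^u(1-s))\one_{\{s<1\}},\quad u=1,2,\dots
\]
Each $\theta_u$ vanishes outside $[1-2^{-u},1)$. The difference $\theta_u-\theta_{u+1}$ is smooth, and its $r$th derivative is $O_r(2^{ur})$.

Given $a\ge1$, define $K$ by $M_K\le a<M_{K+1}$, and let $\ell=a_K$ be the leading digit. Then $a^{(K+1)}=0$ and $a/2\le a^{(K)}=\ell M_K\le a$. Let $A_a$ and $B_{a,u}$ be the pieces of level $K$ at $a$ given by $\varphi(d)=\phi(d/\ell)$ and $\varphi(d)=\theta_u(d/\ell)$, respectively. The \emph{remainder at resolution $u$} is
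\[
R_{a,u}=B_{a,u}+\sum_{k\,:\,2^uM_{k+1}\le a}\Pi_{a,k}.
\]
Since $A_a+B_{a,0}=\Pi_{a,K}$, we have
\begin{equation}\label{e:split}
S_a=A_a+R_{a,0}.
\end{equation}
The symbol of $A_a$ decreases from $1$ to $0$, so $A_a$ is a convex combination of partial sums. Therefore \eqref{e:young} holds for $R_{a,0}$ as well.

\begin{lemma}\label{l:spec}
The symbol of $R_{a,u}$ takes values in $[0,1]$, and its spectrum lies in $[a\exp(-2^{2-u}),a)$.
\end{lemma}

\begin{proof}
The summands have disjoint spectra in $[0,a)$, which gives the first claim. Let $\beta=\max\{\frac12,1-2^{-u}\}$. Each $\Pi_{a,k}$ in the sum has its frequencies at or above $a^{(k+1)}\ge\beta a$.

If $\ell<2^u$, then $B_{a,u}=0$. Otherwise $M_K\le2^{-u}a$, so $a^{(K)}\ge\beta a$, and the frequencies of $B_{a,u}$ are at least $\max\{\frac18,1-2^{-u}\}\beta a$. It remains to note that $\frac1{16}\ge\exp(-4)$, and that $(1-2^{-u})^2\ge\exp(-2^{2-u})$ for $u\ge1$.
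\end{proof}

The kernel estimates follow from two summations by parts. If $F$ is continuous and compactly supported, and $F''$ is a measure of total variation $V$, then
\begin{equation}\label{e:parts}
\Bigl|\sum_{d\in\mathbb Z}F(d)e(dt)\Bigr|\lesssim V\|t\|^{-2}.
\end{equation}

\begin{lemma}\label{l:kernels}
\ 
\begin{enumerate}
\item Let $P$ be one of $\Pi_{a,k}$, $A_a$, $B_{a,u}$, and let $k$ be its level. On $G_k\setminus G_{k+1}$ its kernel has the form
\[
M_k\bigl[\psi_{a^{(k)}}(x)\kappa_1(x_k/m_k)+\psi_{a^{(k+1)}}(x)\kappa_2(x_k/m_k)\bigr],
\]
where $\kappa_1,\kappa_2$ are $1$-periodic and $|\kappa_1'(t)|+|\kappa_2'(t)|\lesssim\|t\|^{-2}$. For $P=A_a$ we have $\kappa_1=0$.
\item The kernel of $B_{a,u}-B_{a,u+1}$ is $M_K\one_{G_K}(x)\kappa(x_K/m_K)$, where
\[
|\kappa(t)|+\ell^{-1}|\kappa'(t)|\lesssim(2^u/\ell)^{1/2}\|t\|^{-3/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $\Pi_{a,k}$, use \eqref{e:Pi}. Next, let $\chi$ be a fixed smooth function on $[0,\infty)$ with bounded support, and let $h>0$. For $F(s)=s\chi(s/h)\one_{\{s\ge0\}}$ we have $V\lesssim1$, uniformly in $h$. By \eqref{e:parts}, the derivative of $\sum_{d\ge0}\chi(d/h)e(\pm dt)$ is $O(\|t\|^{-2})$. This proves the claim for $A_a$. It also covers $B_{a,u}$, because
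\[
\sum_d\theta_u(d/\ell)e(dt)=e(\ell t)\sum_{d\ge1}\chi(2^ud/\ell)e(-dt),
\]
with $\chi=\phi$ if $u\ge1$, and $\chi(s)=(1-\phi(1-s))\one_{[0,1]}(s)$ if $u=0$.

In the second part put $h=\ell2^{-u}$. The operator vanishes if $h<1$. Otherwise, apply the trivial bound and \eqref{e:parts} to $F(s)=(\theta_u-\theta_{u+1})(s/\ell)$ and to $sF(s)/\ell$. Both give $h(1+h\|t\|)^{-2}\le h^{-1/2}\|t\|^{-3/2}$.
\end{proof}

\subsection{Spread sequences}
We need two consequences of Definition~\ref{d:spread}. First, $\lambda_{2n}\ge\exp(c)\lambda_n$. So the indices $n$ with $X\le\lambda_n\le2^tX$ lie in an interval $[n_1,2^{1+t/c}n_1]$, and
\begin{equation}\label{e:logmeasure}
\sum_{n\,:\,X\le\lambda_n\le2^tX}\frac1n\lesssim1+t,\qquad X>0,\ t\ge0 .
\end{equation}
Second, if $n,n'\in[2^i,2^{i+1})$ and $|\log(\lambda_{n'}/\lambda_n)|\le2^{2-u}$, then $|n-n'|\lesssim2^{i-u/\rho}$. Hence, for $X>0$ and $0\le u\le\rho i$,
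\begin{equation}\label{e:count}
\#\{n\in[2^i,2^{i+1}):X\le\lambda_n\le X\exp(2^{2-u})\}\lesssim2^{i-u/\rho}.
\end{equation}

\begin{proposition}\label{p:examples}
Convex sequences satisfy \eqref{e:gap}. Sequences satisfying \eqref{e:gap} are spread, and so are the primes.
\end{proposition}

\begin{proof}
If $\lambda$ is convex, then
\[
\lambda_n\le\lambda_1+(n-1)(\lambda_{n+1}-\lambda_n)\le\lambda_1n(\lambda_{n+1}-\lambda_n),
\]
which is \eqref{e:gap} with $c'=1/\lambda_1$. If \eqref{e:gap} holds with $c'\le1$, then $\log(\lambda_{n+1}/\lambda_n)\ge c'/2n$. Summing gives the definition with $\rho=1$ and $c=c'/4$.

For the primes $p_n$, put $d=n'-n\le n$. The Brun--Titchmarsh inequality gives $p_{n'}-p_n\gtrsim d\log(d+1)$, and $p_n\lesssim n\log(n+1)$. As $s^{-1}\log(s+1)$ is decreasing, $p_{n'}/p_n-1\gtrsim(d/n)^2$.
\end{proof}

\section{The Key Decomposition}\label{s:key}

Let $I$ be an arc of level $k$. Three frequency scales are attached to it, namely $M_k\le|I|^{-1}\le M_{k+1}$. We measure the distance from $a$ to these scales by
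\[
u(I,a)=\Bigl\lfloor\min\bigl\{|\log_2(a/X)|:X\in\{M_k,|I|^{-1},M_{k+1}\}\bigr\}\Bigr\rfloor .
\]
The next lemma replaces an integrable function on $I$ by a bounded one, and replaces $S_a$ by an operator whose spectrum has relative width $O(2^{-u(I,a)})$. It is essential that the error $\Phi$ does not depend on $a$.

\begin{lemma}\label{l:key}
Let $b\in L^1$ be supported in $I$, with $\int b=0$. There are functions $g_a$, $a\ge1$, supported in $I$, and a function $\Phi\ge0$, such that
\begin{gather}
\|g_a\|_\infty\lesssim\langle b\rangle_I,\qquad\|\Phi\|_1\lesssim\|b\|_1,\label{e:size}\\
|S_ab-R_{a,u}g_a|\le\Phi\quad\text{on }G\setminus3I,\qquad0\le u\le u(I,a).\label{e:error}
\end{gather}
\end{lemma}

\begin{proof}
Take $g_a$ from Lemma~\ref{l:two}. Write $\tau=\tau_I$ and $t=t_I(x)$. With $C$ a large absolute constant, set
\[
\Phi(x)=CM_k\|b\|_1\,\tau^{1/2}t^{-3/2},\qquad x\in(I+G_k)\setminus3I,
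\]
and $\Phi=0$ elsewhere. Summing over the cosets of $G_{k+1}$,
\[
\|\Phi\|_1\lesssim\|b\|_1L^{1/2}\sum_{d>L}d^{-3/2}\lesssim\|b\|_1 .
\]
This proves \eqref{e:size}.

We record how cancellation will be used. Suppose that $h$ is supported in $I$, that $\psi$ is a character with $\int h\overline\psi=0$, and that $x\in(I+G_k)\setminus3I$. Subtracting the value of $\kappa$ at one point of $I$ and applying the mean value theorem,
\begin{equation}\label{e:mvt}
\Bigl|\int M_k\psi(x-y)\,\kappa\Bigl(\frac{x_k-y_k}{m_k}\Bigr)h(y)\,dy\Bigr|\le M_k\|h\|_1\,\tau\sup_{\|s\|\ge t}|\kappa'(s)| .
\end{equation}
If $|\kappa'(s)|\lesssim\|s\|^{-2}$, this is $\lesssim M_k\|h\|_1\tau^{1/2}t^{-3/2}$, because $t>\tau$.

By \eqref{e:split},
\begin{equation}\label{e:three}
S_ab-R_{a,u}g_a=A_ab+R_{a,u}(b-g_a)+\sum_{0\le u'<u}(R_{a,u'}-R_{a,u'+1})b .
\end{equation}
Every operator on the right is a sum of pieces at $a$. Those of level greater than $k$ contribute nothing outside $I$, and those of level $k$ contribute nothing outside $I+G_k$, by Lemma~\ref{l:local}. We consider the three terms in turn.

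\emph{The first term.} If $K<k$, then $a^{(k)}=0$, and $A_ab=0$ by Lemma~\ref{l:local}. If $K=k$, apply Lemma~\ref{l:kernels}(1) and \eqref{e:mvt} with $\psi=1$.

\emph{The second term.} The function $b-g_a$ is orthogonal to $\psi_{a^{(k)}}$, so the pieces of level less than $k$ annihilate it. There is at most one piece of level $k$ in $R_{a,u}$. To it we apply Lemma~\ref{l:kernels}(1), and then \eqref{e:mvt} with $\psi=\psi_{a^{(k)}}$ and with $\psi=\psi_{a^{(k+1)}}$. Note that $\|b-g_a\|_1\lesssim\|b\|_1$.

\emph{The third term.} The operator $R_{a,u'}-R_{a,u'+1}$ is $B_{a,u'}-B_{a,u'+1}$ plus at most one projection $\Pi_{a,k'}$, whose level satisfies
\[
2^{u'}M_{k'+1}\le a<2^{u'+1}M_{k'+1}.
\]
Since $u'+1\le u(I,a)$, neither $a/M_k$ nor $a/M_{k+1}$ lies in $(2^{-u'-1},2^{u'+1})$. This excludes $k'=k$. If $k'<k$, then $a<2^{u'+1}M_k$, which forces $a<M_k$. Then $a^{(k)}=0$, and $\Pi_{a,k'}b=0$. So the projections contribute nothing outside $I$.

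The operators $B_{a,u'}-B_{a,u'+1}$ annihilate $b$ if $K<k$. We are left with $K=k$, in which case $a|I|/2\le\ell\tau\le a|I|$. We use Lemma~\ref{l:kernels}(2), and there are two possibilities.

If $a|I|\ge1$, then $2^u\le a|I|\le2\ell\tau$. The size estimate for the kernels bounds the sum at $x$ by a constant times
\[
M_k\|b\|_1t^{-3/2}\sum_{u'<u}(2^{u'}/\ell)^{1/2}\lesssim M_k\|b\|_1\tau^{1/2}t^{-3/2}.
\]
If $a|I|<1$, then $2^u\le(\ell\tau)^{-1}$. Now \eqref{e:mvt}, with $\psi=1$, gives the bound
\[
M_k\|b\|_1t^{-3/2}\,\tau\ell\sum_{u'<u}(2^{u'}/\ell)^{1/2}\lesssim M_k\|b\|_1\tau^{1/2}t^{-3/2}.
\]
All the terms of \eqref{e:three} are now accounted for, and \eqref{e:error} follows.
\end{proof}

\section{The $L^2$ Bound}\label{s:L2}

For an integer $v\ge0$, divide each block of integers $[2^i,2^{i+1})$, $i\ge0$, into $2^{\min\{i,v\}}$ intervals of equal length. Call the resulting partition of the positive integers $\mathcal J_v$. Observe that
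\begin{equation}\label{e:Jsize}
\#J\ge2^{i-v}\ge2^{-v-1}n,\qquad n\in J\subset[2^i,2^{i+1}),\quad J\in\mathcal J_v .
\end{equation}
We study the operators
\[
T_vf=\sup_{J\in\mathcal J_v}\Bigl|\frac1{\#J}\sum_{n\in J}S_{\lambda_n}f\Bigr| .
\]
The following estimate uses standard arguments for orthogonal series. The lacunary maximal inequality that appears in its proof is known; see Young \cite{Y96}.

\begin{proposition}\label{p:L2}
We have $\|T_vf\|_2\lesssim(v+1)\|f\|_2$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{e:Amax}
\Bigl\|\sup_a|A_af|\Bigr\|_2\lesssim\|f\|_2 .
\end{equation}
Let $Q_K$ be the projection onto the frequencies $j\in[M_K,M_{K+1})$ with $j_K\le m_K/2$. For $M_K\le a<M_{K+1}$ we have $A_af=E_Kf+A_aQ_Kf$. On the range of $Q_K$, the operator $A_a$ is convolution in the single variable $x_K$, for normalized counting measure on $\mathbb Z/m_K\mathbb Z$, with
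\[
\sum_{d\in\mathbb Z}\phi(d/\ell)\,e(dx_K/m_K).
\]
By \eqref{e:parts} and the trivial bound, this kernel is $O(\ell(1+\ell\|x_K/m_K\|)^{-2})$. As $\ell<m_K$, it follows that $|A_aQ_Kf|$ is dominated by the Hardy--Littlewood maximal function of $Q_Kf$ in the variable $x_K$. Doob's inequality and the orthogonality of the functions $Q_Kf$ give \eqref{e:Amax}.

The sequence $\lambda_{2^i}$ has successive ratios at least $\exp(c)$. By Lemma~\ref{l:spec}, the spectra of the operators $R_{\lambda_{2^i},0}$ have bounded overlap. With \eqref{e:split} and \eqref{e:Amax}, this yields
\[
\Bigl\|\sup_i|S_{\lambda_{2^i}}f|\Bigr\|_2\lesssim\|f\|_2 .
\]
Each block $[2^i,2^{i+1})$ contains at most $2^v$ intervals of $\mathcal J_v$. The Rademacher--Menshov inequality gives
\[
\Bigl\|\max_{J\subset[2^i,2^{i+1})}|S_{\lambda_{\min J}}f-S_{\lambda_{2^i}}f|\Bigr\|_2\lesssim(v+1)\|S_{\lambda_{2^{i+1}}}f-S_{\lambda_{2^i}}f\|_2 ,
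\]
and the squares of these bounds can be summed over $i$. Finally, the operators
\[
\frac1{\#J}\sum_{n\in J}S_{\lambda_n}-S_{\lambda_{\min J}},\qquad J\in\mathcal J_v,
\]
have symbols bounded by $1$ and pairwise disjoint spectra. So their square function is a contraction on $L^2$. The three estimates together prove the proposition.
\end{proof}

\section{The Weak Type Bound}\label{s:weak}

\begin{proposition}\label{p:weak}
We have $\|T_vf\|_{1,\infty}\lesssim(v+1)\|f\|_1$.
\end{proposition}

\begin{proof}
By homogeneity, it suffices to find a constant $C$ with
\begin{equation}\label{e:goal}
|\{T_vf>C(v+1)\}|\lesssim\|f\|_1 .
\end{equation}
We may assume that $\|f\|_1\le1$. Let $\mathcal I$ consist of the maximal arcs $I\in\mathcal D$ with $\langle f\rangle_I>1$. Then $\langle f\rangle_I\le3$ for $I\in\mathcal I$, and $\sum_{\mathcal I}|I|\le\|f\|_1$. Write
\[
f=f_\infty+b,\qquad b=\sum_{I\in\mathcal I}b_I,\qquad b_I=\Bigl(f-\frac1{|I|}\int_If\Bigr)\one_I .
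\]
We have $|f_\infty|\le3$ a.e.\ and $\|f_\infty\|_1\le\|f\|_1$. Proposition~\ref{p:L2} shows that $|\{T_vf_\infty>v+1\}|\lesssim\|f\|_1$. The set $\Omega=\bigcup_{\mathcal I}3I$ has measure at most $3\|f\|_1$. So it remains to estimate $T_vb$ off $\Omega$.

Apply Lemma~\ref{l:key} to each $b_I$. Let $g_{I,n}$ be the function obtained for $a=\lambda_n$, and let $\Phi$ be the sum over $I$ of the error functions. Then
\[
|g_{I,n}|\lesssim\one_I,\qquad|\{\Phi>1\}|\le\|\Phi\|_1\lesssim\|f\|_1 .
\]
For $2^i\le n<2^{i+1}$, put $u_{I,n}=\min\{\rho i,u(I,\lambda_n)\}$. If $u_{I,n}\le u$, then either $n<2^{u+1}$, or $\lambda_n$ is within a factor $2^{u+1}$ of one of three numbers determined by $I$. By \eqref{e:logmeasure},
\begin{equation}\label{e:active}
\sum_{n\,:\,u_{I,n}\le u}\frac1n\lesssim u+1,\qquad I\in\mathcal I,\ u\ge0 .
\end{equation}

Let $u_0=4\rho(v+1)$, and collect the bounded functions as follows:
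\[
h_n=\sum_{I\,:\,u_{I,n}<u_0}g_{I,n},\qquad h_{n,u}=\sum_{I\,:\,u_0\le u_{I,n}\le u}g_{I,n}.
\]
For $2^i\le n<2^{i+1}$, define
\[
W_{n,u}=\begin{cases}R_{\lambda_n,u}-R_{\lambda_n,u+1},&u<\rho i,\\ R_{\lambda_n,u},&u=\rho i,\\0,&u>\rho i.\end{cases}
\]
Thus $R_{\lambda_n,u_{I,n}}=\sum_{u\ge u_{I,n}}W_{n,u}$. Use \eqref{e:error} with $u=0$ when $u_{I,n}<u_0$, and with $u=u_{I,n}$ otherwise. Summing over $I$, we obtain for every $n$
\[
\Bigl|S_{\lambda_n}b-R_{\lambda_n,0}h_n-\sum_{u\ge u_0}W_{n,u}h_{n,u}\Bigr|\le\Phi\qquad\text{on }G\setminus\Omega .
\]
Consequently $T_vb\le\Phi+F+\sum_{u\ge u_0}F_u$ off $\Omega$, where
\[
F=\sup_{J\in\mathcal J_v}\frac1{\#J}\sum_{n\in J}|R_{\lambda_n,0}h_n|,\qquad F_u=\sup_{J\in\mathcal J_v}\frac1{\#J}\Bigl|\sum_{n\in J}W_{n,u}h_{n,u}\Bigr| .
\]

We estimate $F$ in $L^q$, with $q=v+2$. The arcs in $\mathcal I$ are disjoint, so \eqref{e:young} gives
\[
\|R_{\lambda_n,0}h_n\|_q^q\le(C_1q)^q\sum_{I\,:\,u_{I,n}<u_0}|I|
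\]
for an absolute constant $C_1$. By Jensen's inequality, \eqref{e:Jsize} and \eqref{e:active},
\[
\|F\|_q^q\le\sum_n\frac{2^{v+1}}n\|R_{\lambda_n,0}h_n\|_q^q\lesssim(C_1q)^q\,2^v(v+1)\|f\|_1 .
\]
Chebyshev's inequality yields $|\{F>4C_1q\}|\lesssim\|f\|_1$.

We estimate $F_u$ in $L^2$. Let $J\in\mathcal J_v$ lie in $[2^i,2^{i+1})$, where we may assume that $u\le\rho i$. The symbols of the operators $W_{n,u}$ are bounded by $1$. By Lemma~\ref{l:spec} and \eqref{e:count}, each frequency belongs to the spectrum of $W_{n,u}$ for $O(2^{i-u/\rho})$ indices $n\in J$. Plancherel's theorem and \eqref{e:Jsize} give
\[
\Bigl\|\frac1{\#J}\sum_{n\in J}W_{n,u}h_{n,u}\Bigr\|_2^2\lesssim2^{2v-2i}\,2^{i-u/\rho}\sum_{n\in J}\|h_{n,u}\|_2^2\lesssim2^{2v-u/\rho}\sum_{n\in J}\frac{\|h_{n,u}\|_2^2}n .
\]
Sum over $J$ and apply \eqref{e:active}. Since $2v\le u/2\rho$ for $u\ge u_0$,
\[
\|F_u\|_2^2\lesssim2^{2v-u/\rho}\sum_{I\in\mathcal I}|I|\sum_{n\,:\,u_{I,n}\le u}\frac1n\lesssim2^{-u/2\rho}(u+1)\|f\|_1 .
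\]
Hence $\|\sum_{u\ge u_0}F_u\|_2^2\lesssim\|f\|_1$, and this sum exceeds $1$ on a set of measure $O(\|f\|_1)$. We have proved \eqref{e:goal}.
\end{proof}

To add weak type bounds we use the elementary inequality
\begin{equation}\label{e:add}
\Bigl\|\sum_jH_j\Bigr\|_{1,\infty}\le\Bigl(\sum_j\|H_j\|_{1,\infty}^{1/2}\Bigr)^2 .
\end{equation}
It follows by dividing a given level among the $H_j$ in proportion to $\|H_j\|_{1,\infty}^{1/2}$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We begin with a Vilenkin group, and may assume that $\varepsilon=2^{-v}$. Let $\#J\ge2^{-v}\max J$. The partitions $\mathcal J_w$, $w\ge v$, are nested. Decompose $J$ into the maximal intervals from these partitions that it contains. Those belonging to $\mathcal J_v$ contribute at most $T_vf$ to the average over $J$. For each $w>v$, at most two of them belong to $\mathcal J_w\setminus\mathcal J_{w-1}$, and each of these has length at most $2^{-w}\max J\le2^{v-w}\#J$. Therefore
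\[
\mathcal M_\varepsilon f\le T_vf+2\sum_{w>v}2^{v-w}T_wf .
\]
Proposition~\ref{p:weak} and \eqref{e:add} give \eqref{e:main}.

On the circle, let $S_a^+$ be the projection onto the frequencies in $[0,a)$. Then
\[
S_af=S^+_{a+1}f+\overline{S^+_{a+1}\overline f}-\widehat f(0).
\]
The sequence $\lambda_n+1$ is spread, with $c$ replaced by $c/2$.  So it suffices to prove \eqref{e:main} for the projections $S_a^+$. By density and monotone convergence, we may take $f$ to be a trigonometric polynomial, and restrict the supremum to finitely many $J$.

Choose a Vilenkin group with $m_0$ very large, and set $\widetilde f(x)=f(x_0/m_0)$. For each of the finitely many $a$ involved, $S_a\widetilde f(x)=(S_a^+f)(x_0/m_0)$. Apply the inequality just proved to $\widetilde f$, and let $m_0\to\infty$. Its constant does not depend on $m_0$, and $\|\widetilde f\|_1\to\|f\|_1$. The superlevel sets on the circle are open, so the measure of each is at most the lower limit of the proportion of the points $j/m_0$ that it contains. This gives \eqref{e:main} on $\mathbb T$.
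\end{proof}

\section{Proof of Corollary \ref{c:main}}

We have $w_j\simeq_\alpha(j+1)^{\alpha-1}$ and $w_{h-1}-w_h=(1-\alpha)w_{h-1}/h$. Summation by parts gives
\[
\sum_{n=1}^Nw_{N-n}S_{\lambda_n}f=\sum_{h=1}^{N-1}(w_{h-1}-w_h)\sum_{n=N-h+1}^NS_{\lambda_n}f+w_{N-1}\sum_{n=1}^NS_{\lambda_n}f .
\]
It follows that
\[
|\sigma_N^\alpha f|\lesssim_\alpha N^{-\alpha}\sum_{h=1}^{N-1}h^{\alpha-1}\mathcal M_{h/N}f+\mathcal M_1f\lesssim_\alpha\sum_{v\ge0}2^{-v\alpha}\mathcal M_{2^{-v}}f .
\]
By Theorem~\ref{t:main} and \eqref{e:add}, the right side is of weak type $(1,1)$.

If $f$ is a finite linear combination of characters, then $S_{\lambda_n}f=f$ for all large $n$, so $\sigma_N^\alpha f\to f$ uniformly. Such functions are dense in $L^1$, and the maximal inequality extends a.e.\ convergence to all of $L^1$. For Problem~\ref{p:problem}, take $\alpha=1$ and use Proposition~\ref{p:examples}. \qed

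\section{Proofs of the Lower Bounds}\label{s:lower}

We use Stein's theorem \cite{Stein} in the following form. Let $(U_j)$ be a sequence of bounded, translation invariant operators on $L^1$ of a compact abelian group. If $\sup_j|U_jf|$ is not of weak type $(1,1)$, then there is $f\in L^1$ with $\sup_j|U_jf|=\infty$ a.e.

\subsection{The gap condition}
We prove Theorem~\ref{t:lower}(1). As in the earlier counterexamples, the idea is to make the sequence stay for a long time near a bad partial sum.

For a polynomial $P$, let $P_r$ be the sum of its terms with frequency at most $r$ in absolute value. On both groups there are integrable functions with a.e.\ divergent Fourier series \cite{Zyg,Stein}. Hence, for each $B>0$, there are a polynomial $P$ and an integer $D$ with
\[
\|P\|_1=1,\qquad\Bigl\|\max_{1\le r\le D}|P_r|\Bigr\|_{1,\infty}>B .
\]
Suppose that finitely many terms of $\lambda$ have been chosen. Fix an integer $\Lambda\ge2\sum_j|\widehat P(j)|$. By hypothesis there is $N$, beyond the indices already used, with
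\[
(1+2\delta_N)^{\Lambda^DN}\le1+\frac1{2D}.
\]
Extend $\lambda$ to the indices $n\le N$ in any way that respects the gap condition. Let $A$ be a power of $2$ larger than $4$, $1/\delta_N$ and $(1+\delta_N)\lambda_N$.

For $1\le r\le D$, define $\lambda_n$ on $\Lambda^{r-1}N<n\le\Lambda^rN$ by starting at $rA+1$, and continuing with
\[
\lambda_{n+1}=\lceil(1+\delta_N)\lambda_n\rceil\le(1+2\delta_N)\lambda_n .
\]
Throughout this range,
\[
rA<\lambda_n<(1+\delta_N)\lambda_n\le(rA+1)\Bigl(1+\frac1{2D}\Bigr)<(r+1)A .
\]
Since $\delta_n\le\delta_N$, the gap condition holds within each range and between consecutive ranges.

Let $f(x)=P(Ax)$. On the Walsh group, $Ax$ denotes the shift of $x$ by $\log_2A$ digits. The map $x\mapsto Ax$ preserves measure, and $S_{\lambda_n}f(x)=P_r(Ax)$ on the $r$th range. All partial sums of $f$ are bounded by $\Lambda/2$, so
\[
|\sigma_{\Lambda^rN}f(x)-P_r(Ax)|\le1,\qquad1\le r\le D .
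\]
Thus $\|f\|_1=1$, while $\|\mathcal M_1f\|_{1,\infty}\ge B/2-1$, however the sequence is continued. Repeat the construction with $B\to\infty$. For the resulting sequence $\mathcal M_1$ is not of weak type $(1,1)$, and Stein's theorem completes the proof. \qed

\subsection{Strong means}
We prove Theorem~\ref{t:lower}(2). Let $Hf=\sup_N\frac1N\sum_{n=1}^N|S_nf|$. It is comparable to the supremum of $|Uf|$ over the countably many operators $U=\frac1N\sum_{n\le N}\epsilon_nS_n$ with $\epsilon_n\in\{\pm1,\pm\mathrm i\}$. So it is enough to show that $H$ is not of weak type $(1,1)$.

Let $D_n$ be the kernel of $S_n$. Summing \eqref{e:kernel} over the levels and using \eqref{e:Pi},
\begin{equation}\label{e:dirichlet}
D_n(z)=M_k\frac{\psi_{n^{(k+1)}}(z)-\psi_{n^{(k)}}(z)}{1-e(z_k/m_k)}+O(M_k),\qquad z\in G_k\setminus G_{k+1}.
\end{equation}
Fix $k$ with $m=m_k$ large. For $0\le t<m$, let $y^t$ be the point whose $k$th digit is $t$, whose digit in position $k+1+t$ is $1$, and whose other digits vanish. Let $f$ be the average of the functions $M_{k+m+1}\one_{y^t+G_{k+m+1}}$. Then $\|f\|_1=1$, and
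\[
S_nf(x)=\frac1m\sum_{t=0}^{m-1}D_n(x-y^t),\qquad n\le M_{k+m+1}.
\]

Consider the points $x\in G_k$ for which $s=x_k$ lies in $[m/2,3m/4]$ and $\|x_{k+1}/m_{k+1}\|\ge1/4$. They form a set of measure $\gtrsim1/M_k$. Given such a point, put $N=M_{k+1+s}$. We compute the average of $\overline{\psi_{n^{(k+1)}}(x)}S_nf(x)$ over $0\le n<N$. In this average the digits $n_0,\dots,n_{k+s}$ are independent and uniformly distributed.

For $t=s$, formula \eqref{e:dirichlet} at level $k+1$ gives $|D_n(x-y^s)|\lesssim M_{k+1}$, so this term contributes $O(M_k)$. For $t\ne s$, apply \eqref{e:dirichlet} at level $k$. The term involving $\psi_{n^{(k)}}$ averages to zero in the digit $n_k$. The other term involves the average of $\overline{\psi_{n^{(k+1)}}(y^t)}$, which is $1$ if $t>s$, and $0$ if $t<s$. Hence
\[
\frac1N\sum_{0\le n<N}\overline{\psi_{n^{(k+1)}}(x)}\,S_nf(x)=\frac{M_k}m\sum_{d=1}^{m-1-s}\frac1{1-e(-d/m)}+O(M_k).
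\]
The imaginary part of the sum on the right is $-\frac12\sum_{d=1}^{m-1-s}\cot(\pi d/m)$. As $m/4-1\le m-1-s<m/2$, its absolute value is $\gtrsim m\log m$. Thus $Hf\gtrsim M_k\log m$ on a set of measure $\gtrsim1/M_k$, and $\|Hf\|_{1,\infty}\gtrsim\log m_k$. Since the $m_k$ are unbounded, the proof is complete. \qed

\end{document}
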